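\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{mainprop}[maintheorem]{Proposition}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theor}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{rems}[lem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Af}{\mathfrak A}
\newcommand{\Bf}{\mathfrak B}
\newcommand{\Ff}{\mathfrak F}
\newcommand{\Kf}{\mathfrak K}
\newcommand{\Mf}{\mathfrak M}
\newcommand{\Nf}{\mathfrak N}
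\newcommand{\Pf}{\mathfrak P}
\newcommand{\hf}{\mathfrak h}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Return to equilibrium in a Fermi gas]{Return to equilibrium for a quantum particle\\ in a Fermi gas at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quantum particle moves in $\R^d$, $d\ge3$, and interacts through a pair potential with an infinite ideal Fermi gas at positive temperature. We prove that it thermalizes. For every initial state that is normal with respect to the free gas, translation-invariant observables converge to their values in the interacting equilibrium state. In particular, the momentum distribution has a limit that does not depend on the initial data, and the position distribution spreads out. This holds for every nonzero bounded integrable potential, every mass and every positive temperature, with no scaling limit. The proof adapts a fibration used by Duerinckx and Shirley for random Schr\"odinger operators, with the gas in the role of the random medium. This stationary Floquet--Bloch fibration turns the question into the instability of an embedded eigenvalue, which we establish by means of fermionic Malliavin derivatives and dilations.
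\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
We study a quantum particle of mass $m$ travelling through an ideal gas of fermions in $\R^d$. The formal Hamiltonian is
\begin{equation}\label{eq:H}
H=-\tfrac1{2m}\triangle_x-\tfrac12\sum_j\triangle_{y_j}+\sum_jV(y_j-x),
\end{equation}
where $x$ is the position of the particle and the $y_j$ are those of the fermions. The gas fills all of space, at inverse temperature $\beta$ and chemical potential $\mu$. This is the quantum Rayleigh gas, also known as the Fermi polaron at positive temperature, and it is one of the basic Hamiltonian models of Brownian motion. Collisions should erase all memory of the initial momentum. Writing $p=-i\nabla_x$, and $\rho_t$ for the reduced density matrix of the particle, one therefore expects
\begin{equation}\label{eq:goal}
\lim_{t\to\infty}\tr\big(\rho_t\,g(p)\big)=\int_{\R^d}g\,d\nu
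\end{equation}
for bounded functions $g$, where $\nu$ is the momentum distribution of the particle in thermal equilibrium with the gas. The problem is to derive this irreversible behavior from the reversible dynamics, at fixed values of all parameters.

\medskip
It is useful to look first at \emph{confined} systems in contact with a reservoir. For these, return to equilibrium is a classical subject. It has been proved by scattering methods~\cite{Rob,BM}, by complex deformation~\cite{JP96,BFS}, and by positive commutators~\cite{Mer}. Apart from explicitly solvable models such as those of~\cite{FKM}, these results require weak coupling. In classical mechanics, Jak\v si\'c and Pillet~\cite{JP98} obtained mixing without this restriction for confined systems coupled to a harmonic reservoir; see also~\cite{GLR} for a confined particle in an ideal gas.

\medskip
Much less is known for a particle that is \emph{free to move}. There is then no normalizable equilibrium state, and the conserved quantities to be destroyed by the coupling form a continuum. For a particle in a thermal phonon field, Erd\H os~\cite{Erd} derived a linear Boltzmann equation in the weak coupling limit, on the kinetic timescale. At fixed coupling and for all times, the strongest results known to us are those of De Roeck, Fr\"ohlich and Pizzo~\cite{DFP}, De Roeck and Fr\"ohlich~\cite{DF}, and De Roeck and Kupiainen~\cite{DK}. They reach the finer conclusion of diffusion, but for a heavy particle on a lattice, weakly coupled to Bose fields, and they rely on expansions around a Markovian limit. For the Hamiltonian~\eqref{eq:H} itself, effective dynamics have been derived at zero temperature in high-density limits, see e.g.~\cite{JMPP}. We know of no earlier proof of~\eqref{eq:goal} for this model, even at weak coupling.

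\medskip
In this paper we prove~\eqref{eq:goal} in dimension $d\ge3$, for every nonzero $V\in L^1\cap L^\infty(\R^d)$, every mass, every positive temperature and every chemical potential. More generally, all translation-invariant observables of the particle and the gas return to equilibrium, cf.~Theorem~\ref{th:rte}. The argument is qualitative: it gives no rate of convergence, and it does not prove diffusion.

\subsection{Summary of our approach and results}
Our fibration follows the work of Duerinckx and Shirley~\cite{DS} on Schr\"odinger operators with a stationary random potential. They decompose the dynamics along translations into fibered operators on the probability space. Without disorder these operators have an embedded eigenvalue, and the decay of time correlations expresses its instability. The fibers are then studied through commutators that act on the medium, built from Malliavin calculus and from dilations of the underlying noise. (They later applied commutators on Fock space to quantum friction at zero temperature~\cite{DS2}.) We use the fibration with the probability space replaced by the algebra of the gas in its thermal state. Malliavin derivatives and dilations also appear in the three steps below, in a different role.

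\medskip
First, observables are decomposed according to their behavior under joint translations of the particle and the gas. The invariant ones form an algebra $\Mf$, which describes the system as seen from the particle, and the others are superpositions of products $e^{ik\cdot x}A$ with $A\in\Mf$. The algebra $\Mf$ does carry a normalizable equilibrium state, represented by a vector $\Omega$. The Heisenberg evolution $\tau_t$ then takes the fibered form
\begin{equation}\label{eq:fibration}
\tau_t\big(\chi(x)A\big)\Omega=\int_{\R^d}\widehat\chi(k)\,e^{ik\cdot x}\,e^{itL_k}A\Omega\,\frac{dk}{(2\pi)^d},
\end{equation}
in terms of self-adjoint operators $\{L_k\}_k$, cf.~Proposition~\ref{prop:fibers}. For $V=0$, every function of $p$ gives an eigenvector of $L_0$, so that $0$ is an embedded eigenvalue of infinite multiplicity. We have to show that only $\Omega$ survives when $V\ne0$, and that everything else disperses.

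\medskip
Second, we differentiate observables with respect to the gas. The fermionic Malliavin derivative is the graded commutator with a creation or annihilation operator. We take it with respect to incoming and outgoing fields, which exist by the scattering argument of~\cite{Rob}. Weak limits of $\tau_t(A)$ as $t\to+\infty$ have vanishing outgoing derivatives, and weak limits as $t\to-\infty$ have vanishing incoming derivatives, cf.~Theorem~\ref{th:comm}(i). If return to equilibrium failed, there would be a nontrivial observable with both properties. This last step is an operator version of the Hopf argument for mixing, in the form given by Babillot~\cite{Bab} and Coud\`ene~\cite{Cou}.

\medskip
Third, we use dilations to show that no such observable exists, cf.~Theorem~\ref{th:comm}(ii). In~\cite{DS}, the generator of dilations acts on all excitations of the medium at once. Its commutator with the perturbation grows with their number, and this forces a truncation in the chaos expansion. We dilate a single mode instead. A fermion focused on a ball of radius $\e$ has speed of order $\e^{-1}$ and is spread over many directions, so its total interaction with the particle is $O(\e)$ in operator norm, whatever the particle does. The term of order $\e$ in its scattering amplitude is an explicit function of the position of the particle at the focusing time, cf.~Proposition~\ref{prop:probe}. Hence an observable that commutes with incoming and outgoing fields commutes with $x$ at all times, then with $p$, and is trivial by translation invariance. Reading off an interaction from fast probes is an idea from inverse scattering, see Enss and Weder~\cite{EW}. Here the small parameter is the width of the probe, which is why no assumption on the size of $V$ is needed.

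\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item The letter $C$ stands for constants that depend only on $d,m,\beta,\mu,V$.
\item Scalar products are antilinear in the first variable, $\{A,B\}:=AB+BA$, and $A^\sharp$ means either $A$ or $A^*$. The commutant of a set of operators $\Nf$ is $\Nf'$.
\item We write $\Sc$ for the Schwartz space on $\R^d$, $\widehat\chi(k):=\int_{\R^d}e^{-ik\cdot x}\chi(x)\,dx$, and $V_x:=V(\cdot-x)$.
\item Integrals of operators are taken in the strong operator topology.
\end{enumerate}

\section{Main results}
We now state the results precisely. Their proofs occupy Sections~\ref{sec:fib}--\ref{sec:inst} and Appendix~\ref{app}.

\subsection{Framework}\label{sec:frame}
Throughout, $d\ge3$, $m,\beta\in(0,\infty)$, $\mu\in\R$, and $V\in L^1\cap L^\infty(\R^d)$ is real-valued.

\medskip
The free gas is described in the Araki--Wyss representation~\cite{AW}. Let $\hf:=L^2(\R^d)$, $h:=-\frac12\triangle-\mu$, and $\varrho:=(1+e^{\beta h})^{-1}$. Let $\Fc$ be the fermionic Fock space over $\hf\oplus\bar\hf$, with vacuum $\Omega_F$ and number operator $N$. For $f\in\hf$, set
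\[\psi^*(f):=a^*\big((1-\varrho)^{1/2}f\oplus0\big)+a\big(0\oplus\overline{\varrho^{1/2}f}\big),\qquad\psi(f):=\psi^*(f)^*.\]
These operators satisfy the canonical anticommutation relations, with $\{\psi(f),\psi^*(g)\}=\langle f,g\rangle$ and $\|\psi^\sharp(f)\|=\|f\|$. They generate a von Neumann algebra $\Ff$, on which $\omega_F:=\langle\Omega_F,\cdot\,\Omega_F\rangle$ is the Fermi--Dirac state. Let $L_F$ and $P_F$ be the second quantizations of $h\oplus(-\bar h)$ and of $(-i\nabla)\oplus(-\overline{(-i\nabla)})$, and let $\Gamma_a:=e^{-ia\cdot P_F}$. These operators commute, and
\[e^{itL_F}\psi^*(f)e^{-itL_F}=\psi^*(e^{ith}f),\qquad\Gamma_a\psi^*(f)\Gamma_a^*=\psi^*(f(\cdot-a)).\]
We use the following standard facts, see~\cite[Chapter~17]{DG}. The vector $\Omega_F$ is cyclic and separating for $\Ff$, its modular operator is $e^{-\beta L_F}$, and its modular conjugation $J_F$ commutes with $N$ and with all $\Gamma_a$.

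\medskip
The Hilbert space and the algebra of the coupled system are
\[\Hc:=L^2(\R^d)\otimes\Fc=L^2(\R^d;\Fc),\qquad\Bf:=\mathcal B(L^2(\R^d))\,\bar\otimes\,\Ff=(1\otimes\Ff')'.\]
The initial states that we allow are the normal states of $\Bf$, that is, those given by density matrices on $\Hc$. The main example is $\rho\otimes\omega_F$, with $\rho$ any density matrix for the particle. The Hamiltonian~\eqref{eq:H} is represented by
\[K:=K^\circ+W,\qquad K^\circ:=\tfrac1{2m}|p|^2+L_F,\qquad W:=\int_{\R^d}V(y-x)\,\psi^*(y)\psi(y)\,dy.\]
The unbounded operator $W$ is defined in Appendix~\ref{app}. We write $\Fc_\fin$ and $\Hc_\fin$ for the subspaces of vectors in a bounded spectral subspace of $N$.

\subsection{Fibered operators}
Joint translations of the particle and the gas are implemented by $T_a:=e^{-ia\cdot(p+P_F)}$. We set
\[\Mf:=\{A\in\Bf:T_aAT_a^*=A\text{ for all }a\},\qquad\Mf_k:=e^{ik\cdot x}\,\Mf,\quad k\in\R^d.\]
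Thus $\Mf_k$ consists of the $A\in\Bf$ with $T_aAT_a^*=e^{-ik\cdot a}A$. We call elements of $\Mf$ \emph{stationary observables}. They include the bounded functions of $p$ and all observables of the gas measured relative to the particle.

\begin{mainprop}[Dynamics and equilibrium state]\label{prop:kms}$ $
\begin{enumerate}[(i)]
\item The operator $K$ is essentially self-adjoint on $D(K^\circ)\cap\Hc_\fin$, and $\tau_t(A):=e^{itK}Ae^{-itK}$ leaves $\Bf$ and each $\Mf_k$ invariant.
\item There is a unit vector $\Omega\in\Hc$, cyclic and separating for $\Mf$, such that $\omega:=\langle\Omega,\cdot\,\Omega\rangle$ is a $\beta$-KMS state for $\tau$ on $\Mf$. In particular, $\omega\circ\tau_t=\omega$ on $\Mf$.
\end{enumerate}
\end{mainprop}

\begin{mainprop}[Floquet--Bloch fibration]\label{prop:fibers}
For each $k\in\R^d$ there is a unique self-adjoint operator $L_k$ on $\Hc$ such that
\[\tau_t(e^{ik\cdot x}A)\,\Omega=e^{ik\cdot x}e^{itL_k}A\Omega\qquad\text{for all $A\in\Mf$ and $t\in\R$}.\]
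The decomposition~\eqref{eq:fibration} holds for all $\chi\in\Sc$ and $A\in\Mf$.
\end{mainprop}

\subsection{Commutator approach}
For $f\in\Sc$ we write $f_t:=e^{-ith}f$. By Lemma~\ref{lem:fields} below, the outgoing and incoming fields
\[\psi^\sharp_\pm(f):=\lim_{t\to\pm\infty}\tau_t\big(\psi^\sharp(f_t)\big)\]
exist as norm limits. Let $\theta(A):=(-1)^NA(-1)^N$ be the parity automorphism. We define the Malliavin derivatives of $A\in\Bf$, and their asymptotic versions, by
\[D^\sharp_fA:=\psi^\sharp(f)A-\theta(A)\psi^\sharp(f),\qquad D^\sharp_{\pm,f}A:=\psi_\pm^\sharp(f)A-\theta(A)\psi_\pm^\sharp(f).\]
Let $\Kf_\pm$ be the set of all $A\in\Bf$ such that $D_{\pm,f}A=D^*_{\pm,f}A=0$ for every $f\in\Sc$. (The star in $D^*$ only records the choice of $\psi^*$.) Both sets are closed in the weak operator topology.

\begin{maintheorem}[Incoming and outgoing derivatives]\label{th:comm}
Let $k\in\R^d$.
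\begin{enumerate}[(i)]
\item There is a weakly dense unital $*$-subalgebra $\Pf\subset\Mf$ such that, for all $A\in\Pf$ and $f\in\Sc$,
\[\lim_{t\to\pm\infty}\big\|D^\sharp_{\pm,f}\,\tau_t(e^{ik\cdot x}A)\big\|=0.\]
\item If $V\ne0$, then $\Kf_+\cap\Kf_-\cap\Mf_k$ equals $\C1$ for $k=0$, and $\{0\}$ for $k\ne0$.
\end{enumerate}
\end{maintheorem}

\subsection{Return to equilibrium}
The following is our main result.

\begin{maintheorem}[Return to equilibrium]\label{th:rte}
Assume that $V\ne0$. Then, for all $k\in\R^d$, in the weak operator topology,
\begin{equation}\label{eq:weak}
\lim_{t\to\pm\infty}e^{itL_k}=\one_{k=0}\,|\Omega\rangle\langle\Omega|.
\end{equation}
In particular, $L_k$ has no eigenvalue if $k\ne0$, and the only eigenvalue of $L_0$ is the simple eigenvalue $0$. For every normal state $\varphi$ of $\Bf$ and every $A\in\Mf$,
\begin{equation}\label{eq:rte}
\lim_{t\to\pm\infty}\varphi\big(\tau_t(e^{ik\cdot x}A)\big)=\one_{k=0}\,\omega(A).
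\end{equation}
\end{maintheorem}

For the particle alone, this has the following meaning.

\begin{maincor}[Thermalization and spreading]\label{cor}
Assume that $V\ne0$. Let $\varphi$ be a normal state of $\Bf$, and define the reduced density matrix $\rho_t$ by $\tr(\rho_tB):=\varphi(\tau_t(B\otimes1))$.
\begin{enumerate}[(i)]
\item The limit~\eqref{eq:goal} holds for every bounded Borel function $g$, with $\nu(S):=\omega(\one_S(p))$. This probability measure does not depend on $\varphi$ and is equivalent to Lebesgue measure.
\item For every $r>0$ we have $\lim_{t\to\infty}\sup_{a\in\R^d}\tr\big(\rho_t\one_{|x-a|\le r}\big)=0$.
\end{enumerate}
Moreover, $\omega$ is the only $\tau$-invariant normal state of $\Mf$, and $\Bf$ has no $\tau$-invariant normal state.
\end{maincor}

\begin{rems}$ $
\begin{enumerate}[(a)]
\item The potential need not be small, smooth, radial or of one sign. It may bind fermions to the particle, and it may have zero mean. By Corollary~\ref{cor}(ii), the particle is not self-trapped at any coupling strength.
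\item The assumption $d\ge3$ makes the dispersive decay $|t|^{-d/2}$ integrable. The cases $d=1,2$ are left open.
\item By~\eqref{eq:weak}, the spectral measures of $L_k$, apart from the atom due to $\Omega$, have Fourier transforms that vanish at infinity. We do not prove that they are absolutely continuous.
\end{enumerate}
\end{rems}

\section{Stationary observables and Floquet--Bloch fibration}\label{sec:fib}
Here we prove Propositions~\ref{prop:kms} and~\ref{prop:fibers}. The algebra $\Mf$ is the crossed product of $\Ff$ by translations, and Lemma~\ref{lem:modular} is an instance of the general theory in~\cite[Chapter~X]{Tak}. We give a direct proof. For modular theory and Kaplansky's density theorem, see~\cite{BR}.

\subsection{Stationary observables}
Define the unitary operator $\Vc$ on $\Hc$ by $(\Vc\eta)(x):=\Gamma_x^*\eta(x)$. This is the passage to the frame of the particle. It underlies both the stationary Floquet transform of~\cite{DS} and the transformation of Lee, Low and Pines~\cite{LLP}. For $B\in\Ff$, set
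\[\pi(B):=\Vc^*(1\otimes B)\Vc,\qquad\text{that is,}\qquad(\pi(B)\eta)(x)=\Gamma_xB\Gamma_x^*\,\eta(x).\]
This is the analogue of the stationary extension of a random variable. Write $\lambda_a:=e^{-ia\cdot p}$, and let $\Pf$ be the linear span of the operators $\pi(B)\lambda_a$, where $a\in\R^d$ and $B$ is a polynomial in the fields $\psi^\sharp(g)$, $g\in\Sc$. Since $\lambda_a\pi(B)\lambda_a^*=\pi(\Gamma_a^*B\Gamma_a)$, this is a unital $*$-algebra. It is contained in $\Mf$.

\medskip
Let $G$ be the even, positive, $L^2$-normalized Gaussian with $\widehat G(q)\propto e^{-\beta|q|^2/4m}$. We set
\[\Omega^\circ:=G\otimes\Omega_F,\qquad(J\eta)(x):=\Gamma_xJ_F\,\eta(-x),\qquad L^\circ:=\frac{|p|^2-|p+P_F|^2}{2m}+L_F,\]
where $L^\circ$ is defined by the joint functional calculus of $p,P_F,L_F$. In the state $\Omega^\circ$ the momentum of the particle is Maxwellian.

\begin{lem}\label{lem:modular}
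The algebra $\Pf$ is weakly dense in $\Mf$. The vector $\Omega^\circ$ is cyclic and separating for $\Mf$, with modular conjugation $J$ and modular operator $e^{-\beta L^\circ}$. Moreover, $e^{itL^\circ}$ and $e^{itK^\circ}$ induce the same automorphisms of $\Mf$.
\end{lem}

\begin{proof}
Let $\Nf$ be the weak closure of $\Pf$. It is generated by $\pi(\Ff)$ and the $\lambda_a$.

\step1 $\Omega^\circ$ is cyclic and separating for $\Nf$.\\
We have $\Vc\pi(B)\lambda_a\Omega^\circ=G(\cdot-a)\otimes B\Omega_F$. The translates of $G$ are total in $L^2(\R^d)$ and $\Omega_F$ is cyclic for $\Ff$, so $\Omega^\circ$ is cyclic for $\Nf$. Since $J_F$ commutes with $\Gamma_x$, the map $J$ is an antiunitary involution that fixes $\Omega^\circ$, and
\begin{equation}\label{eq:J}
J\pi(B)J=1\otimes J_FBJ_F,\qquad J\lambda_aJ=T_{-a}.
\end{equation}
These operators commute with $\Nf$. Hence $\Omega^\circ$ is cyclic for $\Nf'$, and so separating for $\Nf$.

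\step2 Identification of the modular objects.\\
Let $A=\pi(B)\lambda_a$ with $B\in\Ff$. Then $(A\Omega^\circ)(x)=G(x-a)\Gamma_xB\Omega_F$, and the Fourier transform of this function is
\[q\ \mapsto\ e^{-ia\cdot(q+P_F)}\,\widehat G(q+P_F)\,B\Omega_F.\]
At momentum $q$, the operator $e^{-\beta L^\circ/2}$ acts as $\widehat G(q)\,\widehat G(q+P_F)^{-1}e^{-\beta L_F/2}$. As $e^{-\beta L_F/2}B\Omega_F=J_FB^*\Omega_F$, the vector $A\Omega^\circ$ lies in the domain of $e^{-\beta L^\circ/2}$, and
\[(e^{-\beta L^\circ/2}A\Omega^\circ)(x)=G(x-a)\,\Gamma_aJ_FB^*\Omega_F.\]
Applying $J$ gives $G(x+a)\Gamma_{x+a}B^*\Omega_F$, which is $(A^*\Omega^\circ)(x)$. Thus
\[Je^{-\beta L^\circ/2}A\Omega^\circ=A^*\Omega^\circ\]
for $A\in\Pf$. Since $\Pf$ is strongly-$*$ dense in $\Nf$ and $Je^{-\beta L^\circ/2}$ is closed, this extends to all $A\in\Nf$.

Next, $e^{itL^\circ}$ is the product of three commuting factors: $e^{it|p|^2/2m}\in\Nf$, the operator $e^{itL_F}$, which normalizes $\Nf$, and $e^{-it|p+P_F|^2/2m}\in\Nf'$. It therefore induces the same automorphism of $\Nf$ as $e^{itK^\circ}$. It also fixes $\Omega^\circ$. The dense subspace $\Nf\Omega^\circ$ is thus invariant under $e^{itL^\circ}$, so it is a core for $e^{-\beta L^\circ/2}$. We conclude that $Je^{-\beta L^\circ/2}$ is the polar decomposition of the closure of $A\Omega^\circ\mapsto A^*\Omega^\circ$.

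\step3 $\Nf=\Mf$.\\
By Tomita's theorem and~\eqref{eq:J}, the algebra $\Nf'=J\Nf J$ is generated by $1\otimes\Ff'$ and the $T_a$. Taking commutants yields $\Nf=\Bf\cap\{T_a\}_a'=\Mf$.
\end{proof}

\subsection{Equilibrium state}
We use the following result of Derezi\'nski, Jak\v si\'c and Pillet.

\begin{theor}[{\cite[Sections~3 and~5]{DJP}}]\label{th:djp}
Let $\Omega^\circ$ be a cyclic and separating unit vector for a von Neumann algebra $\Mf$, with modular conjugation $J$ and modular operator $e^{-\beta L^\circ}$. Let $W$ be a self-adjoint operator affiliated with $\Mf$. Assume that
\begin{enumerate}[\quad$\bullet$]
\item $L^\circ+W$ is essentially self-adjoint on $D(L^\circ)\cap D(W)$;
\item $L^\circ+W-JWJ$ is essentially self-adjoint on $D(L^\circ)\cap D(W)\cap D(JWJ)$;
\item $\|e^{-\beta W/2}\Omega^\circ\|<\infty$.
\end{enumerate}
Then $\Omega^\circ$ belongs to the domain of $e^{-\beta(L^\circ+W)/2}$, and its image is cyclic and separating for $\Mf$. After normalization, this image defines a $\beta$-KMS state for the dynamics $A\mapsto e^{it(L^\circ+W)}Ae^{-it(L^\circ+W)}$ on $\Mf$.
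\end{theor}

\begin{proof}[Proof of Proposition~\ref{prop:kms}]
By definition, $W=\Vc^*(1\otimes\Phi(V))\Vc$, where $\Phi(V)$ is given by Lemma~\ref{lem:Phi}. So $W$ is affiliated with $\Mf$. As $\Vc$ and $J$ commute with $N$, both $W$ and $JWJ$ are $N$-bounded on $\Hc_\fin$ and change $N$ by $0$ or $\pm2$. Lemma~\ref{lem:sa} shows that $K^\circ+W$ is essentially self-adjoint on $D(K^\circ)\cap\Hc_\fin$. It also shows that $L^\circ+W$ and $L^\circ+W-JWJ$ are essentially self-adjoint on $D(L^\circ)\cap\Hc_\fin$, hence on the larger domains of Theorem~\ref{th:djp}.

The free evolution $\tau^\circ_t(A):=e^{itK^\circ}Ae^{-itK^\circ}$ preserves $\Bf$ and each $\Mf_k$, because $K^\circ$ commutes with the $T_a$. By Trotter's formula,
\[u_t:=e^{itK}e^{-itK^\circ}=\lim_{n\to\infty}e^{itW/n}\,\tau^\circ_{t/n}(e^{itW/n})\cdots\tau^\circ_{(n-1)t/n}(e^{itW/n})\]
in the strong topology, so $u_t\in\Mf$. Since $\tau_t(A)=u_t\tau_t^\circ(A)u_t^*$, item~(i) follows.

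By the last assertion of Lemma~\ref{lem:modular}, the same product converges to $e^{it(L^\circ+W)}e^{-itL^\circ}$. Hence $L^\circ+W$ also induces $\tau_t$ on $\Mf$. Finally, Lemma~\ref{lem:Phi}(iii) gives $\|e^{-\beta W/2}\Omega^\circ\|=\|e^{-\beta\Phi(V)/2}\Omega_F\|<\infty$. Item~(ii) now follows from Theorem~\ref{th:djp}.
\end{proof}

Note also that $(-1)^N$ commutes with $K$, so that $\theta$ commutes with $\tau_t$.

\subsection{Floquet--Bloch fibration}
\begin{proof}[Proof of Proposition~\ref{prop:fibers}]
For $A\in\Mf$, set
\begin{equation}\label{eq:tauk}
\tau_t^k(A):=e^{-ik\cdot x}\,\tau_t(e^{ik\cdot x}A).
\end{equation}
By Proposition~\ref{prop:kms}(i), this defines a group of isometries of $\Mf$. We have $\tau_t^k(A)^*\tau_t^k(A)=\tau_t(A^*A)$, so the invariance of $\omega$ gives $\|\tau_t^k(A)\Omega\|=\|A\Omega\|$. As $\Omega$ is cyclic, the maps $A\Omega\mapsto\tau^k_t(A)\Omega$ extend to a strongly continuous unitary group on $\Hc$. We let $L_k$ be its generator. Formula~\eqref{eq:fibration} follows by Fourier inversion of $\chi$.
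\end{proof}

Formally, $L_k=\frac1{2m}(|p+k|^2-|p+P_F|^2)+L_F+W-JWJ$. This expression will not be needed.

\section{Commutator approach}\label{sec:comm}
This section contains the proof of Theorem~\ref{th:comm}. It is purely dynamical and makes no use of the equilibrium state $\omega$.

\subsection{Asymptotic fields}
For $f\in\Sc$, we denote by $\psi^*(V_xf)$ the element of $\Bf$ that acts on $\eta\in L^2(\R^d;\Fc)$ by $\eta(x)\mapsto\psi^*(V_xf)\eta(x)$. Its norm is $\sup_x\|V_xf\|$. We set
\[\psi^\sharp_t(f):=\tau_t\big(\psi^\sharp(f_t)\big),\qquad\kappa(f):=\int_\R\sup_x\|V_xf_t\|\,dt.\]
By the dispersive estimate for the free Schr\"odinger equation,
\begin{equation}\label{eq:disp}
\sup_x\|V_xf_t\|\le\min\Big\{\|V\|_{L^\infty}\|f\|_{L^2},\ (2\pi|t|)^{-d/2}\|V\|_{L^2}\|f\|_{L^1}\Big\},
\end{equation}
so that $\kappa(f)<\infty$, since $d\ge3$.

\begin{lem}\label{lem:fields}
For $f\in\Sc$, the limits $\psi_\pm^\sharp(f):=\lim_{t\to\pm\infty}\psi_t^\sharp(f)$ exist in norm. Writing $\psi_{\pm\infty}^\sharp:=\psi_\pm^\sharp$, we have for all $-\infty\le s\le t\le\infty$,
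\begin{equation}\label{eq:duhamel}
\psi_t^*(f)-\psi_s^*(f)=i\int_s^t\tau_r\big(\psi^*(V_xf_r)\big)\,dr,\qquad\|\psi_t^\sharp(f)-\psi_s^\sharp(f)\|\le\kappa(f).
\end{equation}
In addition,
\[\{\psi_\pm(f),\psi^*_\pm(f)\}=\|f\|^2,\qquad\theta(\psi_\pm^\sharp(f))=-\psi_\pm^\sharp(f),\qquad\tau_t(\psi_\pm^\sharp(f))=\psi^\sharp_\pm(f_{-t}).\]
\end{lem}

\begin{proof}
For $\eta,\eta'\in D(K^\circ)\cap\Hc_\fin$, the free evolution of the fields and Lemma~\ref{lem:Phi}(ii) give
\[\langle K\eta',\psi^*(f)\eta\rangle-\langle\eta',\psi^*(f)K\eta\rangle=\big\langle\eta',\big(\psi^*(hf)+\psi^*(V_xf)\big)\eta\big\rangle.\]
This subspace is a core for $K$ and the fields are bounded, so the identity extends to $\eta,\eta'\in D(K)$. For such vectors we deduce
\[\tfrac d{dt}\langle\eta',\psi_t^*(f)\eta\rangle=i\big\langle\eta',\tau_t(\psi^*(V_xf_t))\eta\big\rangle.\]
This proves~\eqref{eq:duhamel} for finite $s,t$. As $\kappa(f)<\infty$, the norm limits exist and~\eqref{eq:duhamel} extends to infinite $s,t$. The last three identities follow by letting $s\to\pm\infty$ in the corresponding identities for $\psi^\sharp_s$; the third one reads $\tau_t(\psi_s^\sharp(f))=\psi^\sharp_{s+t}(f_{-t})$.
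\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:comm}(i)]
The algebra $\Pf$ is weakly dense in $\Mf$ by Lemma~\ref{lem:modular}. By linearity we may take $A=\pi(B)\lambda_a$, where $B$ is a product of $n$ fields with test functions $g_1,\ldots,g_n\in\Sc$. Replacing $\psi^\sharp_\pm(f)$ by $\psi^\sharp_t(f)$, we find
\[\big\|D^\sharp_{\pm,f}\tau_t(e^{ik\cdot x}A)\big\|\le\big\|D^\sharp_{f_t}(e^{ik\cdot x}A)\big\|+2\|A\|\,\|\psi_\pm^\sharp(f)-\psi_t^\sharp(f)\|.\]
The second term tends to $0$ as $t\to\pm\infty$. For the first one, note that $e^{ik\cdot x}$ and $\lambda_a$ commute with the fields and with $N$, so it is at most $\sup_x\|D^\sharp_{f_t}(\Gamma_xB\Gamma_x^*)\|$. By the anticommutation relations, $D^\sharp_{f_t}(\Gamma_xB\Gamma_x^*)$ is a signed sum of at most $n$ monomials. In each of them one field has been replaced by $\langle f_t,g_j(\cdot-x)\rangle$ or by its conjugate. These scalars are bounded by $\|f_t\|_{L^\infty}\|g_j\|_{L^1}$ uniformly in $x$, and this tends to $0$.
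\end{proof}

\subsection{Dilated probes}
We now let the dilation group act on the test function. For $\e>0$ and $a\in\R^d$, consider the normalized Gaussian
\[f^{\e,a}(y):=(\pi\e^2)^{-d/4}e^{-|y-a|^2/2\e^2}.\]
With $\gamma_\sigma(y):=(\pi\sigma^2)^{-d/2}e^{-|y|^2/\sigma^2}$, set
\[Z_\sigma(z):=\int_{\R^d}\gamma_\sigma(y)V(y-z)\,dy,\qquad Z(z):=\int_\R Z_{|r|}(z)\,dr.\]
Each $Z_\sigma$, $\sigma>0$, belongs to $C_0(\R^d)$, and
\begin{equation}\label{eq:Z}
\|Z_\sigma\|_{L^\infty}\le C\min\{1,\sigma^{-d}\}.
\end{equation}
Hence $Z\in C_0(\R^d)$. If $V\ne0$, then $Z\ne0$: indeed $\widehat\gamma_\sigma>0$, so that
\[\int_{\R^d}V(-z)Z(z)\,dz=\int_\R\int_{\R^d}\widehat\gamma_{|r|}(q)\,|\widehat V(q)|^2\,\frac{dq}{(2\pi)^d}\,dr>0.\]

The next result recovers the position operator $x$ from the asymptotic fields.

\begin{prop}\label{prop:probe}
For all $a\in\R^d$, in the strong operator topology,
\[\lim_{\e\downarrow0}\frac1{i\e}\Big(\big\{\psi_-(f^{\e,a}),\psi_+^*(f^{\e,a})\big\}-1\Big)=Z(x-a).\]
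\end{prop}

\begin{proof}
Write $f=f^{\e,a}$. The argument has three steps.

\step1 The total interaction is small.\\
We have $\|f\|_{L^2}=1$ and $\|f\|_{L^1}\le C\e^{d/2}$. Hence~\eqref{eq:disp} gives
\begin{equation}\label{eq:kappa}
\kappa(f)\le C\int_\R\min\big\{1,(\e/|t|)^{d/2}\big\}\,dt\le C\e.
\end{equation}

\step2 Born approximation in operator norm.\\
By Lemma~\ref{lem:fields},
\[\{\psi_-(f),\psi_+^*(f)\}-1=\{\psi_-(f),\psi_+^*(f)-\psi_-^*(f)\}=i\int_\R\big\{\psi_-(f),\tau_t(\psi^*(V_xf_t))\big\}\,dt.\]
Inside the integral we replace $\psi_-(f)$ by $\psi_t(f)$. By~\eqref{eq:duhamel}, the error has norm at most
\[2\kappa(f)\int_\R\sup_x\|V_xf_t\|\,dt=2\kappa(f)^2.\]
What remains is an anticommutator at equal times,
\[\big\{\psi_t(f),\tau_t(\psi^*(V_xf_t))\big\}=\tau_t\big(\{\psi(f_t),\psi^*(V_xf_t)\}\big)=\tau_t\big(\langle f_t,V_xf_t\rangle\big),\]
where $\langle f_t,V_xf_t\rangle$ is a function of the position operator. Together with~\eqref{eq:kappa}, this yields
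\begin{equation}\label{eq:born}
\Big\|\{\psi_-(f),\psi_+^*(f)\}-1-i\int_\R\tau_t\big(\langle f_t,V_xf_t\rangle\big)\,dt\Big\|\le C\e^2.
\end{equation}

\step3 Passage to the limit.\\
The free evolution of a Gaussian is explicit: $|f_t(y)|^2=\gamma_\sigma(y-a)$ with $\sigma^2=\e^2+t^2/\e^2$. Thus $\langle f_t,V_xf_t\rangle=Z_\sigma(x-a)$, and the substitution $t=\e r$ gives
\[\frac1\e\int_\R\tau_t\big(\langle f_t,V_xf_t\rangle\big)\,dt=\int_\R\tau_{\e r}\big(Z_{\sqrt{\e^2+r^2}}(x-a)\big)\,dr.\]
Fix $r\ne0$. As $\e\downarrow0$, we have $\gamma_{\sqrt{\e^2+r^2}}\to\gamma_{|r|}$ in $L^1(\R^d)$, hence $Z_{\sqrt{\e^2+r^2}}\to Z_{|r|}$ uniformly. Also $e^{\pm i\e rK}\to1$ strongly. So the integrand converges strongly to $Z_{|r|}(x-a)$. By~\eqref{eq:Z}, its norm is at most $C\min\{1,|r|^{-d}\}$. Dominated convergence and~\eqref{eq:born} complete the proof.
\end{proof}

\subsection{Consequences for stationary observables}
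\begin{proof}[Proof of Theorem~\ref{th:comm}(ii)]
Let $\Af$ be the von Neumann algebra generated by all products of two asymptotic fields, each incoming or outgoing. By Lemma~\ref{lem:fields}, it is invariant under $\tau_t$.

\step1 $\Af$ contains $e^{iq\cdot x}$ for all $q\in\R^d$.\\
By Proposition~\ref{prop:probe}, it contains $Z(x-a)$ for all $a$. The function $Z\in C_0(\R^d)$ is real and nonzero, so it has no nonzero period. Its translates therefore separate points and have no common zero. By the Stone--Weierstrass theorem, $\Af$ contains $g(x)$ for all $g\in C_0(\R^d)$. The claim follows by taking bounded pointwise limits.

\step2 $\Af$ contains $e^{iq\cdot p}$ for all $q\in\R^d$.\\
For $t>0$, consider the self-adjoint operator
\[X_t:=t\,e^{iq\cdot x/t}Ke^{-iq\cdot x/t}-\frac{|q|^2}{2mt}.\]
Let $\Dc$ be the algebraic tensor product of $\Sc$ and $D(L_F)\cap\Fc_\fin$. It is contained in $D(K^\circ)\cap\Hc_\fin$, it is invariant under $e^{\pm iq\cdot x/t}$, and it is a core for $X:=-q\cdot p/m$. Since $W$ and $L_F$ commute with functions of $x$, we have for $\eta\in\Dc$,
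\[X_t\eta=tK\eta+X\eta\ \xrightarrow{\ t\downarrow0\ }\ X\eta.\]
Hence $(X_t-i)^{-1}(X-i)\eta\to\eta$, that is, $X_t\to X$ in the strong resolvent sense. It follows that
\[e^{i|q|^2/2mt}\,\tau_t(e^{iq\cdot x/t})\,e^{-iq\cdot x/t}=e^{itK}e^{-iX_t}\ \xrightarrow{\ t\downarrow0\ }\ e^{iq\cdot p/m}\]
strongly. The left-hand side belongs to $\Af$ by Step~1 and by $\tau$-invariance, and $q$ is arbitrary.

\step3 Conclusion.\\
By Steps~1 and~2, $\Af$ contains $\mathcal B(L^2(\R^d))\otimes1$. Let $Q\in\Kf_+\cap\Kf_-\cap\Mf_k$. Every asymptotic field $\phi$ satisfies $\phi Q=\theta(Q)\phi$ and, after applying $\theta$, also $\phi\,\theta(Q)=Q\phi$. For two such fields we get $\phi\phi'Q=\phi\,\theta(Q)\phi'=Q\phi\phi'$. So $Q$ commutes with $\Af$, and therefore $Q=1\otimes B$ with $B\in\Ff$.

The condition $Q\in\Mf_k$ now reads $\Gamma_aB\Gamma_a^*=e^{-ik\cdot a}B$, which implies $\Gamma_aB\Omega_F=e^{-ik\cdot a}B\Omega_F$ for all $a$. On the sector $N=n\ge1$, the operator $P_F$ acts in Fourier variables as multiplication by sums $\pm q_1\pm\cdots\pm q_n$, and it has no eigenvector there. Hence $B\Omega_F=c\,\Omega_F$, with $c=0$ if $k\ne0$. Since $\Omega_F$ is separating for $\Ff$, we obtain $Q=c1$. Conversely, constants clearly belong to $\Kf_\pm$.
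\end{proof}

\section{Instability of the bound states}\label{sec:inst}
It remains to deduce Theorem~\ref{th:rte} and Corollary~\ref{cor}. We use the following elementary fact several times.
\begin{enumerate}[\quad(W)]
\item If $(A_n)_n$ is a bounded sequence in $\Mf$ and $A_n\Omega$ converges weakly to some $\eta$, then $A_n$ converges in the weak operator topology to some $A\in\Mf$ with $A\Omega=\eta$.
\end{enumerate}
Indeed, $A_nB'\Omega=B'A_n\Omega$ for $B'\in\Mf'$, and $\Mf'\Omega$ is dense because $\Omega$ is separating for~$\Mf$.

\begin{proof}[Proof of Theorem~\ref{th:rte}]
Fix $k\in\R^d$. Since $\Hc$ is separable, every sequence of times tending to $+\infty$ has a subsequence $(t_n)_n$ along which $e^{it_nL_k}$ converges weakly to some operator $R_+$. Then $e^{-it_nL_k}$ converges weakly to $R_-:=R_+^*$. Both limits belong to the abelian von Neumann algebra generated by the group $\{e^{itL_k}\}_t$, so
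\begin{equation}\label{eq:normal}
R_-R_+=R_+R_-.
\end{equation}
To prove~\eqref{eq:weak} for both signs, it suffices to show that $R_+=\one_{k=0}|\Omega\rangle\langle\Omega|$.

\step1 For every $A\in\Mf$ there are $A_\pm\in\Mf$ such that
\begin{equation}\label{eq:Apm}
R_\pm A\Omega=A_\pm\Omega,\qquad\|A_\pm\|\le\|A\|,\qquad e^{ik\cdot x}A_\pm\in\Kf_\pm.
\end{equation}
With the notation~\eqref{eq:tauk}, the vectors $\tau^k_{\pm t_n}(A)\Omega=e^{\pm it_nL_k}A\Omega$ converge weakly to $R_\pm A\Omega$. By~(W), the operators $\tau^k_{\pm t_n}(A)$ converge weakly to some $A_\pm\in\Mf$ with the first two properties.

If $A\in\Pf$, the third property follows from Theorem~\ref{th:comm}(i). Indeed, $e^{ik\cdot x}A_\pm$ is the weak limit of $\tau_{\pm t_n}(e^{ik\cdot x}A)$, and the maps $D^\sharp_{\pm,f}$ are weakly continuous.

For general $A\in\Mf$, Kaplansky's theorem provides a bounded sequence $(A^j)_j$ in $\Pf$ that converges strongly to $A$. Then $(A^j_\pm)_j$ is bounded, and
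\[A_\pm^j\Omega=R_\pm A^j\Omega\ \to\ R_\pm A\Omega=A_\pm\Omega.\]
By~(W), and since $\Omega$ is separating, $A^j_\pm\to A_\pm$ weakly. As $\Kf_\pm$ is weakly closed, \eqref{eq:Apm} is proved.

\step2 Identification of $R_+$.\\
Let $A\in\Mf$. Applying Step~1 twice and using~\eqref{eq:normal}, we get
\[(A_+)_-\,\Omega=R_-R_+A\Omega=R_+R_-A\Omega=(A_-)_+\,\Omega.\]
As $\Omega$ is separating, $(A_+)_-$ and $(A_-)_+$ are the same operator $Q\in\Mf$. By the first expression, $e^{ik\cdot x}Q\in\Kf_-$, and by the second, $e^{ik\cdot x}Q\in\Kf_+$. Theorem~\ref{th:comm}(ii) then gives $Q=c1$, with $c=0$ if $k\ne0$. Therefore
\[\|R_+A\Omega\|^2=\langle A\Omega,R_-R_+A\Omega\rangle=\langle A\Omega,Q\Omega\rangle=c\,\overline{\omega(A)}.\]
If $k\ne0$, this shows that $R_+=0$ on the dense subspace $\Mf\Omega$. If $k=0$, it shows that $R_+A\Omega=0$ whenever $\omega(A)=0$. Since also $R_+\Omega=\Omega$ in that case, we obtain $R_+=|\Omega\rangle\langle\Omega|$. This proves~\eqref{eq:weak}, and the statement on eigenvalues is an immediate consequence.

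\step3 Proof of~\eqref{eq:rte}.\\
By~\eqref{eq:weak}, we have $\tau_t^k(A)\Omega\to\one_{k=0}\,\omega(A)\Omega$ weakly as $t\to\pm\infty$. By~(W),
\[\tau_t(e^{ik\cdot x}A)=e^{ik\cdot x}\tau_t^k(A)\ \to\ \one_{k=0}\,\omega(A)1\]
in the weak operator topology. This family is bounded, so the convergence also holds against every density matrix on $\Hc$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The limit in~(i) is~\eqref{eq:rte} with $k=0$ and $A=g(p)$. Since $\Omega$ is separating, $\nu(S)=\|\one_S(p)\Omega\|^2$ vanishes exactly when $\one_S(p)=0$, that is, when $S$ is Lebesgue-negligible.

For~(ii), choose $\chi\in\Sc$ with $\chi\ge\one_{\{|\cdot|\le r\}}$. Then
\[\sup_a\,\tr\big(\rho_t\one_{|x-a|\le r}\big)\le\int_{\R^d}|\widehat\chi(k)|\,\big|\varphi(\tau_t(e^{ik\cdot x}))\big|\,\frac{dk}{(2\pi)^d},\]
which tends to $0$ by~\eqref{eq:rte} and dominated convergence.

A normal state of $\Mf$ extends to a normal state of $\Bf$. If it is invariant on $\Mf$, then it equals $\omega$ by~\eqref{eq:rte}. Finally, an invariant normal state of $\Bf$ would give probability zero to every ball by~(ii), which is impossible.
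\end{proof}

\appendix
\section{Self-adjointness with an unbounded interaction}\label{app}
The number of fermions in a bounded region is unbounded, and so is $W$. We record here the two facts that were used to deal with this. The first one is a version of Carleman's criterion for Jacobi matrices.

\begin{lem}\label{lem:sa}
Let $X$ be a self-adjoint operator on $\Hc$ that commutes strongly with $N$. Let $Y$ be a symmetric operator on $\Hc_\fin$ that changes $N$ by at most $2$ and satisfies $\|Y\eta\|\le C\|(N+1)\eta\|$. Then $X+Y$ is essentially self-adjoint on $D(X)\cap\Hc_\fin$. The same holds with $\Fc$ in place of $\Hc$.
\end{lem}

\begin{proof}
Let $\eta$ be orthogonal to the range of $X+Y\pm i$, and set $\eta_n:=\one_{N\le n}\eta$. On the range of $\one_{N\le n}$, the operator $X$ is self-adjoint and $Y$ is bounded. The orthogonality relation therefore implies $\eta_n\in D(X)$. Taking the imaginary part of $\langle\eta,(X+Y\pm i)\eta_n\rangle=0$, we find
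\[\|\eta_n\|^2\le|\langle\eta-\eta_n,Y\eta_n\rangle|\le C(n+1)\,\|\one_{|N-n|\le2}\,\eta\|^2.\]
Hence $\sum_n(n+1)^{-1}\|\eta_n\|^2<\infty$. Since $\|\eta_n\|$ increases to $\|\eta\|$, this forces $\eta=0$.
\end{proof}

The second one is the usual construction of one-body operators in a quasi-free representation, cf.~\cite{Lun}. For a self-adjoint operator $w=\sum_jc_j|u_j\rangle\langle u_j|$ of finite rank on $\hf$, with $(u_j)_j$ orthonormal, set $\Phi(w):=\sum_jc_j\psi^*(u_j)\psi(u_j)\in\Ff$. Write $r:=\varrho^{1/2}$ and $s:=(1-\varrho)^{1/2}$. Normal ordering gives
\begin{equation}\label{eq:Phi}
\Phi(w)=\tr(rwr)+d\Gamma\big(sws\oplus(-\overline{rwr})\big)+b^*(swr)+b(swr).
\end{equation}
Here $b^*(c)$ creates a pair in $\hf\otimes\bar\hf$ whose wave function is the Hilbert--Schmidt operator $c$, and $b(c)$ is its adjoint, so that $\|b^\sharp(c)\eta\|\le C\|c\|_\HS\|(N+1)\eta\|$. Since $V\in L^1(\R^d)$ and the Fourier symbol of $\varrho$ is integrable, the operator $|V|^{1/2}r$ is Hilbert--Schmidt. The right-hand side of~\eqref{eq:Phi} thus makes sense on $\Fc_\fin$ for $w=V$, and we take it as the definition of $\Phi(V)$. The interaction is
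\[W:=\Vc^*\big(1\otimes\Phi(V)\big)\Vc.\]

\begin{lem}\label{lem:Phi}
The operator $\Phi(V)$ changes $N$ by $0$ or $\pm2$, satisfies $\|\Phi(V)\eta\|\le C\|(N+1)\eta\|$, and is essentially self-adjoint on $\Fc_\fin$. Moreover,
\begin{enumerate}[(i)]
\item its closure is affiliated with $\Ff$;
\item $[\Gamma_x\Phi(V)\Gamma_x^*,\psi^*(f)]=\psi^*(V_xf)$ on $\Fc_\fin$, for all $x\in\R^d$ and $f\in\hf$;
\item $\|e^{-\beta\Phi(V)/2}\Omega_F\|<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertions follow from~\eqref{eq:Phi} and Lemma~\ref{lem:sa}. Let $\Pi_n$ be orthogonal projections of finite rank that converge strongly to the identity on $\hf$, and set
\[w_n:=|V|^{1/2}\,\Pi_n\operatorname{sgn}(V)\,\Pi_n\,|V|^{1/2}.\]
Then $\|w_n\|\le\|V\|_{L^\infty}$ and $w_n\to V$ strongly. Also $w_nr\to Vr$ in Hilbert--Schmidt norm, and $rw_nr\to rVr$ in trace norm. By~\eqref{eq:Phi}, we get $\Phi(w_n)\eta\to\Phi(V)\eta$ for $\eta\in\Fc_\fin$. Hence $\Phi(w_n)\to\Phi(V)$ in the strong resolvent sense, which proves~(i). Passing to the limit in $[\Phi(w_n),\psi^*(f)]=\psi^*(w_nf)$ proves~(ii) for $x=0$, and the general case follows by translation.

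For~(iii), note that $e^{-\beta\Phi(w)}=\prod_j\big(1+(e^{-\beta c_j}-1)\psi^*(u_j)\psi(u_j)\big)$ for $w$ of finite rank. Wick's rule then gives
\[\omega_F\big(e^{-\beta\Phi(w_n)}\big)=\det\big(1+r(e^{-\beta w_n}-1)r\big)\le\exp\tr\big(r(e^{-\beta w_n}-1)r\big).\]
Since $e^{-\beta w_n}-1\le-\beta w_n+Cw_n^2$, the right-hand side is at most
\[\exp\big(\beta\,|\!\tr(rw_nr)|+C\|w_nr\|_\HS^2\big),\]
which is bounded uniformly in $n$. The spectral measures of $\Phi(w_n)$ in the state $\Omega_F$ converge weakly to that of $\Phi(V)$, and~(iii) follows by lower semicontinuity.
\end{proof}

\end{document}
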